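# Stable clusters of at most $n+1$ bubbles are spherical

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every stable cluster of $k\le n+1$ bubbles in $\mathbb R^n$ or $\mathbb S^n$ is a spherical Voronoi partition with connected cells. No minimality, symmetry or topological hypothesis is made, and unequal surface tensions are allowed. In particular, a stable double bubble in any dimension is either the standard double bubble or a pair of round spheres. The main step is a sharp lower bound $n+2$ for the Morse index of any non-spherical stationary cluster. It comes from test functions with values in a Clifford module, for which the second variation is minus a sum of squares.

## 1. Introduction

### 1.1 Background

Garcke and Gößwein [GG] proved that standard double bubbles are stable equilibria of the surface diffusion flow. This paper treats the converse question: which equilibrium clusters can be stable?

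For one bubble the answer is the round sphere [BdC, BdCE]. For two bubbles, the conjecture that the standard double bubble is the only connected stable one goes back at least to Hutchings, Morgan, Ritoré and Ros [HMRR]. The best results known to me are the following.

* Morgan and Wichiramala [MW] proved the conjecture in the plane.
* [HMRR] proved it for double bubbles of revolution with connected regions.
* Milman and Neeman [MN1] proved that stable clusters with a **reflection symmetry** have spherical interfaces. They deduced that global minimisers with $k\le n$ are spherical Voronoi with connected cells. The symmetry comes from bisecting and reflecting a global minimiser, which is not possible for a merely stable cluster.

Much more is known about **global minimisers**. They are standard for $k=2$ [HMRR, R, L], and Milman and Neeman proved that standard bubbles minimise for $k\le\min(5,n)$ [MN1, MN2]. The recent preprints [P1–P4] announce Sullivan's conjecture in the whole range $k\le n+1$. Their announced theorems concern global minimisers. I have not been able to compare proofs, and nothing below depends on them. Stability of standard bubbles was established in [MX].

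Here we treat all stable clusters in Sullivan's range $k\le n+1$.

### 1.2 Definitions

Let $n\ge2$ and $m=n-1$. Let $M$ be $\mathbb R^n$, with $\sigma=0$, or the unit sphere $\mathbb S^n\subset\mathbb R^{n+1}$, with $\sigma=1$.

A **$k$-cluster** $\Omega$ consists of disjoint nonempty open *cells* $\Omega_0,\dots,\Omega_k\subset M$, not assumed connected, with $\Omega_1,\dots,\Omega_k$ bounded. We require $\Sigma=M\setminus\bigcup_i\Omega_i$ to be compact, of finite $\mathcal H^m$-measure, and a disjoint union $\Sigma^1\cup\Sigma^2\cup S$ of the following sets.

1. $\Sigma^1$ is the set of points near which $\Sigma$ is a smooth hypersurface separating two different cells. It is dense in $\Sigma$.
2. $\Sigma^2$ is the set of points near which a smooth diffeomorphism takes $\Sigma$ to $Y\times\mathbb R^{n-2}$, with three different cells in the three sectors. Here $Y$ is the union of three planar rays at $120^\circ$.
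3. The closed remainder $S$ is a countable union of compact sets of finite $\mathcal H^{n-3}$-measure. If $n=2$, then $S=\emptyset$.

This includes all clusters in $\mathbb R^3$ obeying Plateau's laws [T], and perimeter-minimising clusters in every dimension [CES, MN1]. Nothing is assumed about the curvature near $S$.

Let $\Sigma_{ij}\subset\Sigma^1$ be the interface between $\Omega_i$ and $\Omega_j$. These cells are *adjacent* if $\Sigma_{ij}\ne\emptyset$. The surface tensions are
$$w_{ij}=|e_i-e_j|,\qquad e_0,\dots,e_k\in\mathbb R^k\ \text{ affinely independent}.$$
A regular simplex gives ordinary soap bubbles. For $k=2$ we get all tensions satisfying the strict triangle inequalities. Put $d\mu=w_{ij}\,d\mathcal H^m$ on $\Sigma_{ij}$.

On $\Sigma_{ij}$, let $\mathbf n$ be the unit normal from $\Omega_i$ to $\Omega_j$. Put $A=\nabla\mathbf n$, $\kappa=\operatorname{tr}A/m$ and $A^\circ=A-\kappa\,\mathrm{Id}$. The cluster is **stationary** if there are constants $\lambda_0=0,\lambda_1,\dots,\lambda_k$ such that, for every smooth vector field $X$,
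$$\int\operatorname{div}_\Sigma X\,d\mu=\sum_{i=1}^k\lambda_i\int_{\Omega_i}\operatorname{div}X .\tag{1}$$
Then $m\,w_{ij}\kappa=\lambda_i-\lambda_j$ on $\Sigma_{ij}$.

At a point of $\Sigma^2$ we always orient the three sheets cyclically, as $ij$, $jl$, $li$. Stationarity gives
$$\sum_{\rm cyc}w\,\mathbf n=0,\qquad \sum_{\rm cyc}w\,\kappa=0.\tag{2}$$
Let $\Pi$ be the plane normal to $\Sigma^2$, and $\nu$ the outer conormal of a sheet. The three frames $(\mathbf n,\nu)$ of $\Pi$ differ by rotations through constant angles.

A **field** $f$ is a family of functions $f_{ij}=-f_{ji}$ on $\Sigma_{ij}$, locally Lipschitz up to $\Sigma^2$, with $\sum_{\rm cyc}wf=0$ on $\Sigma^2$. On $\Sigma^2$ there is then a unique $X_f\in\Pi$ with $X_f\cdot\mathbf n=f$ on all three sheets. A **test field** is a field vanishing near $S$. A field is **volume preserving** if $\delta_i(f):=\sum_{j\ne i}\int_{\Sigma_{ij}}f_{ij}\,d\mathcal H^m$ vanishes for all $i$.

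The second variation of $\mu(\Sigma)-\sum_{i\geq1}\lambda_i|\Omega_i|$ is (see [HMRR, DG, MN1])
$$Q(f)=\int\Big(|\nabla^\Sigma f|^2-(|A|^2+m\sigma)f^2\Big)d\mu-\int_{\Sigma^2}\sum_{\rm cyc}w\,A(\nu,\nu)\,(X_f\cdot\mathbf n)(X_f\cdot\nu)\,d\mathcal H^{m-1}.\tag{3}$$

A stationary cluster is **stable** if $Q(f)\ge0$ for all volume-preserving test fields. By density it suffices to consider smooth ones, and these are normal components of smooth vector fields vanishing near $S$. So every cluster that is stable in the usual sense is stable in this sense.

The **index** $\operatorname{ind}\Omega$ is the supremum of the dimensions of spaces of test fields on which $Q$ is negative definite. A stable $k$-cluster has index at most $k$.

We use two spaces of functions $\mathcal L\subset\mathcal M$, of dimensions $n+1$ and $n+2$:

* on $\mathbb R^n$, $\ \mathcal L=\{b\cdot x+c\}$ and $\mathcal M=\{\frac a2|x|^2+b\cdot x+c\}$;
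* on $\mathbb S^n$, $\ \mathcal L=\{b\cdot x\}$ and $\mathcal M=\{b\cdot x+c\}$.

For $k\le n+1$, view $\mathbb R^k\subset\mathbb R^{n+1}$. A cluster is **standard** if it is a Möbius image of the partition of $\mathbb S^n$ into the cells $\{e_i\cdot x<e_j\cdot x\ \forall j\ne i\}$, stereographically projected when $M=\mathbb R^n$. For $k=2$ this means three spherical caps meeting along a common $(n-2)$-sphere at Young's angles.

### 1.3 Results

**Theorem A.** *Let $\Omega$ be a stable $k$-cluster in $\mathbb R^n$ or $\mathbb S^n$ with $k\le n+1$. Then every cell is connected, and there are $s_0,\dots,s_k\in\mathcal M$ with*
$$\Omega_i=\{s_i<s_j\ \text{ for all }j\ne i\}.\tag{4}$$
*In particular, each interface lies in a single round sphere or hyperplane.*

*If every two cells are adjacent, then $\Omega$ is standard. Otherwise $\Omega$ has a Jacobi field that is not induced by a rigid motion.*

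Here a *Jacobi field* is a smooth volume-preserving field $h$, bounded with bounded gradient, such that $Q(h,g)=0$ for all volume-preserving test fields $g$. Thus only standard bubbles can be strictly stable. In $\mathbb R^3$ the theorem covers double, triple and quadruple bubbles.

**Corollary B (stable double bubbles).** *A stable $2$-cluster in $\mathbb R^n$ or $\mathbb S^n$, $n\ge2$, is a standard double bubble, or else $\Sigma$ consists of two round spheres with at most one common point.*

In $\mathbb R^n$ both alternatives are stable: the first because it is minimising [L], the second because round spheres are stable.

**Theorem C.** *Let $\Omega$ be a stationary cluster in $\mathbb R^n$ or $\mathbb S^n$, with any number of cells. If $A^\circ\not\equiv0$, then $\operatorname{ind}\Omega\ge n+2$.*

The bound is attained by the Clifford torus in $\mathbb S^3$, which has index $5$.

**Corollary D.** *A stationary $2$-cluster with connected cells and $\Sigma^2\neq\emptyset$ is either standard, or $Q$ is negative definite on an $n$-dimensional space of volume-preserving test fields.*

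This applies to the equilibria of the flow studied in [GG]. Linearised surface diffusion is the $H^{-1}$-gradient flow of $Q$ on volume-preserving fields (see [DG]). So the standard double bubbles are its only linearly stable equilibria.

For $k\ge3$ we do not decide which non-standard clusters of the form (4) are stable.

### 1.4 The idea

Milman and Neeman [MN1] observed that the junction term in (3) cancels when $Q$ is summed over the variations that push out one cell at a time with a common speed $u$. Their symmetry makes all these variations volume preserving.

We replace $u$ by a function with values in a Clifford module $\mathbb R^N$. The junction term still cancels, and volume preservation now costs only $Nk$ linear conditions. After coupling with suitable conformal fields, we get a family of dimension $N(n+2)$ on which $Q$ is minus a sum of squares. For $k\le n+1$, some nonzero member of the family is volume preserving.

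The Voronoi description, and the convexity and connectedness arguments in Lemmas 7 and 9, adapt ideas of [MN1].

## 2. Preliminaries

From now on $\Omega$ is stationary. Integrals with no indicated measure are taken against $\mu$. For a function $u$ on $M$, write $u_{\mathbf n}=\nabla u\cdot\mathbf n$ and
$$Du=\kappa u-u_{\mathbf n}.$$

The closed set $\Sigma^2\cup S$ is $\mathcal H^m$-null, so it does not disconnect any connected open set. In particular, the adjacency graph of the cells is connected.

The cells have finite perimeter. The Gauss–Green theorem turns (1) into
$$\int\operatorname{div}_\Sigma X=m\int\kappa\,X\cdot\mathbf n .\tag{5}$$
For divergence-free vector fields $Z_0,\dots,Z_k$ it also gives
$$\sum_{i<j}\int_{\Sigma_{ij}}(Z_i-Z_j)\cdot\mathbf n\,d\mathcal H^m=0.\tag{6}$$

For $\tau$ tangent to $\Sigma^2$ we have $A(\tau,\tau)=-\nabla_\tau\tau\cdot\mathbf n$. Hence (2) gives $\sum_{\rm cyc}wA(\nu,\nu)=0$, and so the bilinear form $\sum_{\rm cyc}wA(\nu,\nu)(X\cdot\mathbf n)(X'\cdot\nu)$ on $\Pi$ is symmetric. Integrating by parts, for a smooth field $h$ and a test field $g$,
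$$Q(h,g)=-\int g\,Lh+\int_{\Sigma^2}\sum_{\rm cyc}w\,g\,\beta(h)\,d\mathcal H^{m-1},\tag{7}$$
where
$$L=\Delta_\Sigma+|A|^2+m\sigma,\qquad \beta(h)=\partial_\nu h-A(\nu,\nu)\,X_h\cdot\nu .$$
The junction term in (7) vanishes whenever $\beta(h)$ is the same on the three sheets.

**Lemma 1.** *For $\varepsilon>0$ there is a smooth $\eta_\varepsilon:M\to[0,1]$ that vanishes near $S$, equals $1$ outside the $\varepsilon$-neighbourhood of $S$, and satisfies $\int|\nabla\eta_\varepsilon|^2\le\varepsilon^2$.*

*Proof.* By (5), the varifold defined by $\mu$ has bounded mean curvature. The monotonicity formula gives $\mu(B_r)\le Cr^m$.

Let $T$ be compact with $\mathcal H^{m-2}(T)<\infty$. Cover it by finitely many arbitrarily small balls $B_{r_a}(x_a)$ with $\sum r_a^{m-2}\le C_T$. Take cutoffs $\zeta_a$ equal to $1$ on these balls, supported in the doubled balls, with $|\nabla\zeta_a|\le2/r_a$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, with $\chi(0)=0$ and $\chi=1$ on $[1,\infty)$.

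The function $\zeta=\chi(\sum\zeta_a^2)$ equals $1$ near $T$. By Cauchy–Schwarz, $|\nabla\zeta|^2\le C\sum|\nabla\zeta_a|^2$, so $\int|\nabla\zeta|^2\le C_T'$. Now average $R$ such functions, each supported in the interior of the set where the previous one equals $1$. The average has energy at most $C_T'/R$.

Write $S=\bigcup_{p\geq 1} T_p$ with each $T_p$ as above. We obtain functions $\zeta^{(p)}$, equal to $1$ near $T_p$ and supported within distance $\varepsilon$ of $S$, with $\|\nabla\zeta^{(p)}\|_{L^2(\mu)}\le2^{-p}\varepsilon$. Since $S$ is compact, a finite product $\prod_p(1-\zeta^{(p)})$ works. ∎

We write $\eta=\eta_\varepsilon$. All limits below are as $\varepsilon\to0$.

A vector field $X$ is *conformal with factor $u$* if the symmetric part of $\nabla X$ is $u\,\mathrm{Id}$. Every $u\in\mathcal L$ is such a factor: take $X=ux-\frac12|x|^2\nabla u$ on $\mathbb R^n$, and $X=-\nabla u$ on $\mathbb S^n$.

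**Lemma 2.** *Suppose $\int|A|^2<\infty$. Let $X$ be conformal with factor $u$, let $h=X\cdot\mathbf n$, and let $f$ be a bounded field with $\nabla^\Sigma f\in L^2(\mu)$. Then*
$$\lim Q(\eta f,\eta h)=\lim Q(f,\eta^2h)=-m\int f\,Du .$$

*Proof.* The mean curvature $m\kappa$ is locally constant, so along the flow of $X$ it changes at the rate $-Lh$. By the conformal transformation law, this rate also equals $-m\kappa u+mu_{\mathbf n}$. Thus $Lh=m\,Du$.

On $\Sigma^2$, let $\tau$ be the component of $X$ tangent to $\Sigma^2$. Then
$$\beta(h)=\nabla_\nu X\cdot\mathbf n+\nabla_\tau\mathbf n\cdot\nu .$$
The first term involves only the skew part of $\nabla X$. Since the three frames differ by constant rotations, both terms are the same on the three sheets. By (7), $Q(\eta^2f,h)=-m\int\eta^2f\,Du$. Finally,
$$Q(\eta f,\eta h)-Q(\eta^2f,h)=\int\Big(|\nabla^\Sigma\eta|^2fh+\eta\,\nabla^\Sigma\eta\cdot(h\nabla^\Sigma f-f\nabla^\Sigma h)\Big)\longrightarrow0,$$
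because $|\nabla^\Sigma h|\le C(1+|A|)$. The same holds with $f$ and $h$ exchanged. ∎

## 3. The Clifford identity

In this section $k$ is arbitrary. Choose real symmetric $N\times N$ matrices $\gamma_1,\dots,\gamma_{k+1}$ that anticommute pairwise and square to $I$. For example, take $N=2^{k+1}$ and
$$\gamma_p=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(p-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes I_2^{\otimes(k+1-p)} .$$
Put $\gamma_*=\gamma_{k+1}$, and $\gamma(v)=\sum_{p\le k}v_p\gamma_p$ for $v\in\mathbb R^k$. Then $\gamma_*\gamma(v)$ is skew, and
$$\langle\gamma(v)\xi,\gamma(v')\xi\rangle=(v\cdot v')\,|\xi|^2\qquad(\xi\in\mathbb R^N).\tag{8}$$
On $\Sigma_{ij}$ define the constant symmetric orthogonal matrix
$$G=\gamma(e_i-e_j)/w_{ij}.$$
For an $\mathbb R^N$-valued field, $Q$ denotes the sum over its $N$ components.

**Lemma 3.** *Let $\psi:M\to\mathbb R^N$ be smooth and vanish near $S$. Then the components of $G\psi$ are test fields, and*
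$$Q(G\psi)=q(\psi):=\int\Big(|\nabla^\Sigma\psi|^2-(|A|^2+m\sigma)|\psi|^2\Big).$$

*Proof.* We have $\sum_{\rm cyc}wG=0$, so the components are fields. Since $G$ is orthogonal and locally constant, the first integral in (3) equals $q(\psi)$.

At a junction, the three vectors $w\mathbf n$ form a closed triangle. So do $e_i-e_j$, $e_j-e_l$, $e_l-e_i$, with the same side lengths. Hence there is a linear isometry $\iota:\Pi\to\mathbb R^k$ with $G=\gamma(\iota\mathbf n)$ on all three sheets.

The vector $X^\alpha\in\Pi$ associated with the $\alpha$-th component of $G\psi$ therefore satisfies $X^\alpha\cdot v=(\gamma(\iota v)\psi)^\alpha$ for all $v\in\Pi$. By (8),
$$\sum_\alpha(X^\alpha\cdot\mathbf n)(X^\alpha\cdot\nu)=\langle\gamma(\iota\mathbf n)\psi,\gamma(\iota\nu)\psi\rangle=(\mathbf n\cdot\nu)|\psi|^2=0 .$$
So the junction term vanishes pointwise. ∎

**Lemma 4.** *If $\operatorname{ind}\Omega<\infty$, then $\int|A|^2<\infty$.*

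*Proof.* The form $Q$ is nonnegative on the $Q$-orthogonal complement of a maximal negative subspace. Choose a smooth $\zeta$ that equals $1$ near $S$ and vanishes near the supports of the fields in that subspace. For a unit vector $\xi$, Lemma 3 gives $q(\zeta\eta\xi)\ge0$. Thus
$$\int|A|^2\zeta^2\eta^2\le\int|\nabla(\zeta\eta)|^2\le C.$$
Apply Fatou's lemma, and note that $A$ is bounded away from $S$. ∎

To a pair $(\ell,\varphi)\in\mathcal L^N\times\mathbb R^N$ we associate a function $\psi\in\mathcal M^N$ and an $\mathbb R^N$-valued field $F$:
$$\begin{aligned}
&\text{on }\mathbb R^n:&&\psi=\ell,&&F=G\psi+(x\cdot\mathbf n)\varphi;\\
&\text{on }\mathbb S^n:&&\psi=\ell+\gamma_*\varphi,&&F=G\psi+\gamma_*\psi_{\mathbf n}.
\end{aligned}$$

**Proposition 5.** *If $\int|A|^2<\infty$, then*
$$\lim Q(\eta F)=-\int\Big(|A^\circ|^2|\psi|^2+m\,|D\psi+G\varphi|^2\Big).\tag{9}$$

*Proof.* Lemmas 1 and 3 give $Q(\eta G\psi)\to q(\psi)$. The remaining terms are computed with Lemma 2. Recall that $|A|^2=|A^\circ|^2+m\kappa^2$.

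*Euclidean case.* Let $u$ be affine with gradient $b$. Apply (5) to $ub$, and apply (1) to the divergence-free field $|b|^2x-n\,ub$. This gives
$$\int|\nabla^\Sigma u|^2=m\int\kappa\,u\,u_{\mathbf n},\qquad \int|\nabla^\Sigma u|^2=m\int u_{\mathbf n}^2 .$$
Take twice the first identity minus the second, and sum over the components of $\psi$. We obtain
$$q(\psi)=-\int\big(|A^\circ|^2|\psi|^2+m|D\psi|^2\big).$$

The vector field $x$ is conformal with factor $1$, and $D1=\kappa$. So the cross term tends to $-2m\int\kappa\langle G\psi,\varphi\rangle$. Applying (6) to the constant fields $Z_i=\nabla\langle\gamma(e_i)\psi,\varphi\rangle$ gives $\int\langle G\psi_{\mathbf n},\varphi\rangle=0$. The limit of the cross term is therefore
$$-2m\int\langle D\psi,G\varphi\rangle .$$
By Lemma 2 and (5), the last term tends to
$$-m|\varphi|^2\int\kappa\,x\cdot\mathbf n=-m\int|G\varphi|^2 .$$
The three terms add up to (9).

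*Spherical case.* Put $c=\gamma_*\varphi$, so that $\psi=\ell+c$. Each $\nabla\ell^\alpha$ is conformal with factor $-\ell^\alpha$. Applying (5) to $\sum_\alpha\psi^\alpha\nabla\ell^\alpha$ and to $\nabla\langle\ell,c\rangle$ gives
$$\int|\nabla^\Sigma\psi|^2=m\int\big(\kappa\langle\psi,\psi_{\mathbf n}\rangle+\langle\psi,\ell\rangle\big),\qquad \int\kappa\langle\psi_{\mathbf n},c\rangle=-\int\langle\ell,c\rangle .$$
By the first identity,
$$q(\psi)=-\int|A^\circ|^2|\psi|^2-m\int\big(\langle\kappa\psi,D\psi\rangle+\langle\psi,c\rangle\big).$$
By Lemma 2, the relation $D\ell=D\psi-\kappa c$ and the second identity,
$$\lim Q(\eta\gamma_*\psi_{\mathbf n})=m\int\langle\psi_{\mathbf n},D\ell\rangle=m\int\big(\langle\psi_{\mathbf n},D\psi\rangle+\langle\ell,c\rangle\big).$$
The sum of these two terms is
$$-\int|A^\circ|^2|\psi|^2-m\int\big(|D\psi|^2+|c|^2\big).$$

The cross term tends to $2m\int\langle J\psi,D\ell\rangle$, where $J=\gamma_*G$. Since $J$ is skew,
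$$\langle J\psi,D\ell\rangle=-\langle J\ell,\ell_{\mathbf n}\rangle+\langle Jc,D\psi\rangle .$$
The fields $Z_i=\sum_\alpha(\gamma_*\gamma(e_i)\ell)^\alpha\,\nabla\ell^\alpha$ are divergence free, because $\gamma_*\gamma(e_i)$ is skew and $\Delta\ell=-n\ell$. So (6) gives $\int\langle J\ell,\ell_{\mathbf n}\rangle=0$. Finally, $Jc=-G\varphi$ and $|c|=|G\varphi|$, and (9) follows. ∎

**Corollary 6.** *If $\operatorname{ind}\Omega\le n+1$, there is $(\ell,\varphi)\ne0$ with*
$$|\psi|\,A^\circ=0\quad\text{and}\quad D\psi+G\varphi=0\qquad\text{on }\Sigma^1 .\tag{10}$$
*If $\operatorname{ind}\Omega\le n$, there is such a pair with $\varphi=0$.*

*Proof.* Lemma 4 allows us to use (9). Suppose (10) has no nonzero solution. Then the right side of (9) is negative definite on $\mathcal L^N\times\mathbb R^N$, which has dimension $N(n+2)$. Hence so is $(\ell,\varphi)\mapsto Q(\eta F)$ for small $\varepsilon$.

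On $\mathbb R^N$-valued test fields, however, $Q$ is nonnegative on a subspace of codimension $N\operatorname{ind}\Omega$. So $\operatorname{ind}\Omega\ge n+2$, a contradiction. For the second claim, apply the same argument to $\mathcal L^N\times\{0\}$. ∎

**Proof of Theorem C.** Suppose $\operatorname{ind}\Omega\le n+1$, and take a nonzero solution of (10). Then $\psi\not\equiv0$, since otherwise $G\varphi=0$ and $(\ell,\varphi)=0$. The relatively open set $\{A^\circ\ne0\}\subset\Sigma^1$ therefore lies in the zero set of a nonzero element of $\mathcal M$. So it lies in a round sphere or hyperplane. These are umbilic, so the set is empty. ∎

## 4. Clusters with spherical interfaces

In this section assume $A^\circ\equiv0$.

Each $u\in\mathcal M$ satisfies $\nabla^2u=\theta_u\,\mathrm{Id}$ for a function $\theta_u$. For $u,v\in\mathcal M$, the expression
$$(u|v)=\nabla u\cdot\nabla v-u\theta_v-v\theta_u-\sigma uv$$
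is constant on $M$. Explicitly, $(u|u)$ equals $|b|^2-2ac$ on $\mathbb R^n$ and $|b|^2-c^2$ on $\mathbb S^n$. We use the following standard facts.

* This form has signature $(n+1,1)$, and $\mathcal L^\perp$ consists of the constants.
* A nonzero $u$ changes sign exactly when $(u|u)>0$. Its zero set is then a sphere or hyperplane, on which $|\nabla u|^2=(u|u)$. Otherwise $u$ has at most one zero.
* Möbius maps and stereographic projections act isometrically on these spaces, by pull-back and division by the conformal factor. The Möbius maps of $\mathbb S^n$ realise all time-orientation-preserving Lorentz transformations.

Each component of $\Sigma^1$ is an open piece of a sphere or hyperplane. So there is a unique $s\in\mathcal M$ with $s=0$ and $\nabla s=w\mathbf n$ on it. There $\theta_s=w\kappa$, and hence
$$(s|s)=w^2,\qquad (s|u)=-w\,Du\quad(u\in\mathcal M).\tag{11}$$
By (2) and (11), $\sum_{\rm cyc}s=0$ at every junction.

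The set $M\setminus S$ is simply connected, by general position, since $\mathcal H^{n-2}(S)=0$. We can therefore assign $s_C\in\mathcal M$ to each component $C$ of $M\setminus\Sigma$ so that
$$s=s_C-s_{C'}\quad\text{wherever }\mathbf n\text{ points from }C\text{ to }C'.$$
We normalise $s_C=0$ for one component of $\Omega_0$. A connected subset of $M\setminus\Sigma$ inherits the function of the component containing it. If $V\in\mathcal M$ satisfies $DV=0$, then all $s_C$ lie in $V^\perp$, by (11).

**Lemma 7.** *Let $0\ne V\in\mathcal M$ satisfy $DV=0$, and let $U$ be a component of $\{V\ne0\}$. If $C\ne C'$ are components of $U\setminus\Sigma$, then $s_C<s_{C'}$ on $C$. If there are finitely many such components, then*
$$C=\{x\in U:\ s_C(x)<s_{C'}(x)\ \text{ for all }C'\ne C\}.$$

*Proof.* We use only two properties: the $s_C$ lie in $V^\perp$, and $s_C-s_{C'}$ passes from negative to positive across an interface from $C$ to $C'$. Both are Möbius invariant. So we may assume that $M=\mathbb S^n$, adding $\infty$ to $\Omega_0$ if necessary, and that $V$ is $1$, $1-x_{n+1}$ or $x_{n+1}$.

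Write $x=(x',x_{n+1})$. In the three cases put
$$y(x)=x,\qquad y(x)=(x',1-x_{n+1}),\qquad y(x)=(x',1).$$
The elements of $V^\perp$ are exactly the linear functions of $y$. The map $(t,x)\mapsto t\,y(x)$ is a diffeomorphism of $(0,\infty)\times U$ onto, respectively, $\mathbb R^{n+1}\setminus\{0\}$, an open half-space, or the convex cone $\{|y'|<y_{n+1}\}$. For $B\subset U$, let $\widehat B$ be the image of $(0,\infty)\times B$.

For almost every $(y_0,y_1)\in\widehat{C'}\times\widehat C$, the segment from $y_0$ to $y_1$ has the following properties.

* It stays in $\widehat U$.
* It misses the $\mathcal H^n$-null cone over $(\Sigma^2\cup S)\cap U$.
* It is transverse to the cone over $\Sigma^1\cap U$, which lies in countably many hyperplanes.

Such a segment crosses interfaces finitely many times, and at least once. Consider the function on the segment that equals $s_B$ in $\widehat B$, for each component $B$ of $U\setminus\Sigma$. It is continuous and piecewise affine, and its slope strictly drops at each crossing. Hence $s_C(y_1)<s_{C'}(y_1)$.

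So the linear function $s_{C'}-s_C$ is positive almost everywhere on the open set $\widehat C$, and therefore everywhere on it.

In the finite case, the displayed set is open, contains $C$, and meets no other component. It thus contains no point of $\Sigma^1$, and by density no point of $\Sigma$. So it equals $C$. ∎

For quantities $t_C$ attached to complementary regions of $\Sigma$, write $[t]=(t_C-t_{C'})/w$ wherever $\mathbf n$ points from $C$ to $C'$.

**Lemma 8.** *Let $O\subset M$ be open. Attach $t_C\in\mathcal M$ to the components of $O\setminus\Sigma$, and suppose that $D[t]=0$ on $\Sigma^1\cap O$. Then in $O$, the values of $[t]$ define a smooth field $h$ with $Lh=-m\,([t]\,|\,1)$, and $\beta(h)$ is the same on the three sheets at each junction.*

*Proof.* For $u\in\mathcal M$ we have $\Delta_\Sigma u=m\theta_u-m\kappa u_{\mathbf n}$. Hence
$$Lu=-m(u|1)+m\kappa\,Du,$$
which gives the formula for $Lh$.

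At $x\in\Sigma^2$, the three functions $[t]$ and the three numbers $\kappa$ satisfy the same linear relation as the three normals. So there are linear maps $v\mapsto u_v\in\mathcal M$ and $v\mapsto\kappa_v\in\mathbb R$ on $\Pi$ that send each normal to the corresponding $[t]$ and $\kappa$. Note that $u_v(x)=X_h\cdot v$.

Consider the bilinear form $T(v,v')=\partial_{v'}u_v(x)-\kappa_v\,u_{v'}(x)$ on $\Pi$. It satisfies $T(\mathbf n,\mathbf n)=-D[t]=0$ for three pairwise independent vectors, so it is skew. Therefore $\beta(h)=T(\mathbf n,\nu)$ is the same on all three sheets. ∎

**Lemma 9.** *Suppose in addition that $\Omega$ is stable, and that $0\ne\ell\in\mathcal L$ satisfies $D\ell=0$. Then $\ell$ changes sign, and each cell has at most one component in $U=\{\ell>0\}$.*

*Proof.* If $\ell$ did not change sign, we would have $M=\mathbb R^n$ and $\ell$ constant. Then $\kappa\equiv0$, contradicting (5) for $X=x$.

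Let $E=\{\ell=0\}$. On $E$ we have $\ell_{\mathbf n}=0$, so $\Sigma^1$ and $\Sigma^2$ meet $E$ orthogonally. Suppose that $C\ne C'$ are components of $U\setminus\Sigma$ lying in the same cell.

*Step 1: a volume-preserving field.* For real functions $a,a'$ on the countable set of components of $U\setminus\Sigma$, put
$$\mathcal E(a,a')=\int_{U}\ell\,[a][a']\,d\mu .$$
This is the Dirichlet form of a connected weighted graph of finite total weight. Functions of finite energy, modulo constants, form a Hilbert space on which $a'\mapsto a'_C-a'_{C'}$ is continuous. So there is $a$ with
$$\mathcal E(a,a')=a'_C-a'_{C'}\quad\text{for all }a'\text{ of finite energy}.\tag{12}$$
It is the unique minimiser of $\frac12\mathcal E(a,a)-(a_C-a_{C'})$. Truncating $a$ at the levels $a_{C'}$ and $a_C$ does not increase this functional, so $a$ is bounded.

Let $f=[a]\,\ell$ in $U$, and $f=0$ elsewhere. This is a bounded field with bounded gradient. Taking $a'$ in (12) to be the indicator of $\Omega_i$ gives $\delta_i(f)=0$.

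*Step 2: $Q(f,g)=0$ for every test field $g$.* Apply Lemma 8 in $U$ with $t=a\ell$, noting that $(\ell|1)=0$. Integration by parts over $\Sigma\cap U$ shows that $Q(f,g)=0$ whenever the test field $g$ vanishes on $E$. In particular $Q(f,\eta^2f)=0$, and so
$$Q(\eta f)=\int|\nabla^\Sigma\eta|^2f^2\longrightarrow0 .$$

Fix test fields $g_1,\dots,g_k$ supported in $\Sigma^1\setminus E$, with linearly independent volume variations. For a test field $g$, let $\bar g$ be the unique volume-preserving field in $g+\operatorname{span}(g_1,\dots,g_k)$. Then $Q(f,\bar g)=Q(f,g)$.

Since $\delta_i(\eta f)\to0$, we have $Q(\overline{\eta f})\to0$ and $Q(\overline{\eta f},\bar g)\to Q(f,\bar g)$. Stability gives the Cauchy–Schwarz inequality
$$Q(\overline{\eta f},\bar g)^2\le Q(\overline{\eta f})\,Q(\bar g).$$
Hence $Q(f,g)=0$.

*Step 3: contradiction.* Step 2 and Lemma 2 give $\int f\,Du=0$ for every $u\in\mathcal L$. Put $a^u_B=(s_B|u)$ for each component $B$ of $U\setminus\Sigma$. By (11), $[a^u]=-Du$, which is bounded, so $a^u$ has finite energy. By (12),
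$$0=\mathcal E(a,a^u)=(s_C-s_{C'}\,|\,u)\qquad\text{for all }u\in\mathcal L .$$
Thus $s_C-s_{C'}$ is constant. But by Lemma 7 it is negative on $C$ and positive on $C'$. ∎

## 5. Proof of Theorem A

We have $\operatorname{ind}\Omega\le k\le n+1$. By Theorem C, $A^\circ\equiv0$, so Section 4 applies. Put
$$K=\{\ell\in\mathcal L:\ D\ell=0\}.$$

**Step 1. If $K=0$, then all cells are connected.**

By the second part of Corollary 6, $\operatorname{ind}\Omega=k=n+1$. Suppose that $\Omega_p$ is disconnected. Declare one of its bounded components to be a new cell $\Omega_{k+1}$. Define $e_{k+1}\in\mathbb R^{k+1}$ by rotating $e_p$ out of $\mathbb R^k$ about the affine span of the other $e_j$.

The points $e_0,\dots,e_{k+1}$ are affinely independent, and every interface keeps its tension. We obtain a stationary $(k+1)$-cluster with the same form $Q$, and hence with index $n+1$.

Apply Corollary 6 to this new cluster. Since $K=0$, the solution of (10) has $\varphi\ne0$, say $|\varphi|=1$. For $v\in\mathbb R^{k+1}$ put
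$$u_v=-\langle\psi,\gamma(v)\varphi\rangle .$$
Then $u_v\in\mathcal L$. (On the sphere this uses $\langle\gamma_*\varphi,\gamma(v)\varphi\rangle=0$.) By (8) and (10),
$$Du_v=v\cdot(e_i-e_j)/w_{ij}\quad\text{on }\Sigma_{ij}.$$
The vectors $e_i-e_j$ for adjacent pairs span $\mathbb R^{k+1}$, so $v\mapsto u_v$ is injective. This is impossible, because $k+1=n+2>\dim\mathcal L$.

**Step 2. There is $0\ne V\in\mathcal M$ with $DV=0$ such that each cell has at most one component in each component of $\{V\ne0\}$.**

If $K\ne0$, take $0\ne V\in K$ and apply Lemma 9 to $V$ and to $-V$.

If $K=0$, Step 1 shows that there are only $k+1$ functions $s_0=0,s_1,\dots,s_k$. Since $k<\dim\mathcal M$, some $V\ne0$ is orthogonal to all of them, and $DV=0$ by (11). By Lemma 7, distinct components of $U\setminus\Sigma$ carry distinct functions, for each component $U$ of $\{V\neq0\}$. So they lie in distinct cells.

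**Step 3. Every cell is connected and meets every component of $\{V\ne0\}$.**

If $V$ does not change sign, then $K=0$ and $\{V\ne0\}$ is connected, so Step 1 suffices.

Otherwise let $U$ be one side of $E=\{V=0\}$, and let $C$ be a component of $U\setminus\Sigma$. Use the coordinate $x'$ from the proof of Lemma 7. It identifies $U$ with the open unit ball $B\subset\mathbb R^n$, identifies $E$ with $\partial B$, and makes the functions $s_{C'}$ affine. There are at most $n+2$ components. So Lemma 7 gives $C=B\cap P$, where $P$ is an open convex polyhedron defined by at most $n+1$ inequalities.

Suppose that $P\subset B$. Then $P$ is bounded, so it is a simplex. There are then exactly $n+1$ other components, one across each facet.

A generic point of an $(n-2)$-face of $P$ is not in $S$. It is not in $\Sigma^1$ either, since $\partial P$ has a corner there. So it lies in $\Sigma^2$, and the components across the two facets that meet there are adjacent. Thus all $n+2$ components are pairwise adjacent.

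By (11), the $n+1$ vectors $s_{C'}-s_C$ now have the same Gram matrix as the edges at one vertex of the simplex $e_0,\dots,e_{n+1}$. This matrix is positive definite. But these vectors lie in $V^\perp$, which has signature $(n,1)$. This is a contradiction.

Hence $P$ meets $\partial B$ in a nonempty relatively open set. Since $DV=0$, the interfaces are transverse to $E$, so $\mathcal H^m(\Sigma\cap E)=0$. Some point of $P\cap\partial B$ therefore lies outside $\Sigma$, and the cell containing $C$ continues across $E$ there.

By Step 2, each cell thus has exactly one component on each side of $E$, and these two are joined. So the cell is connected.

**Step 4. Formula (4).**

Write $s_i=s_{\Omega_i}$. By Lemma 7 and Step 3, for $j\ne i$ we have $s_i<s_j$ on the dense subset $\Omega_i\cap\{V\ne0\}$ of $\Omega_i$. The function $s_j-s_i$ changes sign, so its gradient does not vanish on its zero set. Hence $s_i<s_j$ on all of $\Omega_i$.

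The right side of (4) is therefore an open set that contains $\Omega_i$ and meets no other cell. It contains no point of $\Sigma^1$, and hence none of $\Sigma$. This proves (4).

**Step 5. If all cells are pairwise adjacent, then $\Omega$ is standard.**

By (11), $(s_i-s_j\,|\,s_i-s_j)=|e_i-e_j|^2$ for all $i,j$. Pass to $\mathbb S^n$. The functions $s_i-s_0$ then have the same positive definite Gram matrix as the linear functions $(e_i-e_0)\cdot x$. So a Lorentz transformation takes the first family to the second.

Composing with $b\cdot x+c\mapsto b\cdot x-c$ if necessary, we may assume that it preserves time orientation. It is then induced by a Möbius map, and (4) shows that $\Omega$ is standard.

**Step 6. Otherwise there is a Jacobi field not induced by a rigid motion.**

Let $r<k(k+1)/2$ be the number of adjacent pairs. Consider $t_0=0$ and $t_1,\dots,t_k\in\mathcal M$ such that $(t_i-t_j\,|\,s_i-s_j)=0$ for all adjacent pairs and the field $h=[t]$ is volume preserving. These are $r+k$ linear conditions on $k(n+2)$ unknowns.

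By (11), $D[t]=0$. Lemma 8 and (7) give
$$Q(h,g)=m\sum_i(t_i|1)\,\delta_i(g)$$
for all test fields $g$. So $h$ is a Jacobi field.

If $h=0$, then $t_i-t_j$ and its gradient vanish on $\Sigma_{ij}$. This forces $t_i=t_j$ for adjacent cells, so $t=0$. The space of Jacobi fields therefore has dimension at least $k(n+1)-r$.

The map $\ell\wedge\ell'\mapsto\ell\nabla\ell'-\ell'\nabla\ell$ identifies $\Lambda^2\mathcal L$ with the Killing fields of $M$. Those coming from $\Lambda^2K$ are tangent to $\Sigma^1$. By (11), $\dim K\ge n+1-k$. So the normal components of Killing fields span a space of dimension at most
$$\binom{n+1}2-\binom{n+1-k}2=k(n+1)-\frac{k(k+1)}2<k(n+1)-r .$$
Some Jacobi field is therefore not of this form. ∎

## 6. Double bubbles

**Proof of Corollary B.** Theorem A applies. If the three cells are pairwise adjacent, then $\Omega$ is standard.

Otherwise let $\Sigma_{il}=\emptyset$, and let $j$ be the third index. Then $\Sigma\subset\overline{\Omega_j}$. The connected set $\{s_i<s_j\}$ contains $\Omega_i$ and misses $\overline{\Omega_j}$. It therefore misses $\Sigma$, and so it equals $\Omega_i$. Likewise $\Omega_l=\{s_l<s_j\}$.

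Thus the compact set $\Sigma$ is the union of two round spheres that bound disjoint regions. They are distinct because $\Omega_j\ne\emptyset$. So they have at most one common point. ∎

**Proof of Corollary D.** If $A^\circ\not\equiv0$, Theorem C gives a negative subspace of dimension $n+2$. The two volume constraints leave a subspace of dimension at least $n$.

If $A^\circ\equiv0$, Section 4 attaches functions $s_0=0,s_1,s_2$ to the three connected cells. Since $\Sigma^2\ne\emptyset$, the cells are pairwise adjacent. By (11), $s_1$ and $s_2$ span a positive definite plane. Choose $V$ orthogonal to this plane with $(V|V)<0$. Then $V$ has no zeros, so Lemma 7 with $U=M$ gives (4). Step 5 of Section 5 now shows that $\Omega$ is standard. ∎

## References

[BdC] J. L. Barbosa, M. do Carmo, *Stability of hypersurfaces with constant mean curvature*, Math. Z. 185 (1984).

[BdCE] J. L. Barbosa, M. do Carmo, J. Eschenburg, *Stability of hypersurfaces of constant mean curvature in Riemannian manifolds*, Math. Z. 197 (1988).

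[CES] M. Colombo, N. Edelen, L. Spolaor, *The singular set of minimal surfaces near polyhedral cones*, J. Differential Geom. 120 (2022).

[DG] D. Depner, H. Garcke, *Linearized stability analysis of surface diffusion for hypersurfaces with triple lines*, Hokkaido Math. J. 42 (2013).

[GG] H. Garcke, M. Gößwein, *Non-linear stability of double bubbles under surface diffusion*, arXiv:1910.01041.

[HMRR] M. Hutchings, F. Morgan, M. Ritoré, A. Ros, *Proof of the double bubble conjecture*, Ann. of Math. 155 (2002).

[L] G. Lawlor, *Double bubbles for immiscible fluids in $\mathbb R^n$*, J. Geom. Anal. 24 (2014).

[MN1] E. Milman, J. Neeman, *The structure of isoperimetric bubbles on $\mathbb R^n$ and $\mathbb S^n$*, Acta Math. 234 (2025).

[MN2] E. Milman, J. Neeman, *Plateau bubbles and the quintuple bubble theorem on $\mathbb S^n$*, arXiv:2307.08164.

[MW] F. Morgan, W. Wichiramala, *The standard double bubble is the unique stable double bubble in $\mathbb R^2$*, Proc. Amer. Math. Soc. 130 (2002).

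[MX] E. Milman, B. Xu, *Standard bubbles (and other Möbius-flat partitions) on model spaces are stable*, arXiv:2504.11185.

[P1] *Noncritical multi-bubbles and hyperbolic double bubbles*, arXiv:2611.00252.

[P2] *Sullivan's multi-bubble isoperimetric conjecture and its spherical analogue*, arXiv:2612.10723.

[P3] *Spherical and Euclidean multi-bubble problem: critical case*, arXiv:2612.11573.

[P4] *The critical case of the spherical and Euclidean multi-bubble inequalities*, arXiv:2612.13811.

[R] B. Reichardt, *Proof of the double bubble conjecture in $\mathbb R^n$*, J. Geom. Anal. 18 (2008).

[T] J. Taylor, *The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces*, Ann. of Math. 103 (1976).
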